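# Dividing the sphere into congruent Borel sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mycielski asked in 1957 whether the 2-sphere can be partitioned into $r$ pieces, congruent under rotations, without the axiom of choice. Wagon asked whether the pieces can be Lebesgue measurable. Both questions were open for every $r\ge3$. We construct explicit Borel partitions for every $r\ge 6$ divisible by 2 or 3, and Lebesgue measurable ones for $r=4,5$. If reflections are allowed, we obtain Borel partitions for every $r\ge157$.

## 1. Introduction

The sphere $S^{d-1}$ is *$r$-divisible* if there are a set $A$ and rotations $\gamma_1,\dots,\gamma_r\in SO(d)$ such that the sets $\gamma_iA$ partition $S^{d-1}$. No point may be omitted or covered twice. On $S^2$, half-open lunes cover everything except the two poles, and these two points are the whole difficulty.

The sphere $S^2$ is not 2-divisible. With the axiom of choice it is $r$-divisible for all $r\ge3$ (Robinson [R], Mycielski [M1]). Mycielski [M2] asked whether choice can be avoided. Wagon [W, Question 4.15] asked whether the pieces can be Lebesgue measurable; his question concerns $r=3$, and is recorded for general $r$ in [CMU, GIP]. The best previous results are these.

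- Conley, Marks and Unger [CMU] obtained pieces with the Baire property for all $r\ge3$, using choice on a meagre set.
- Conley, Grebík and Pikhurko [CGP] showed that measurable pieces are impossible for generic rotations, and that rotations generating a finite group never divide $S^2$.
- Grebík, Ikenmeyer and Pikhurko [GIP] extended the generic obstruction to partially generic tuples. They note that measurable $r$-divisibility of $S^2$ is open for all $r\ge3$.
- For even $d$, Borel pieces are easy to find. For odd $d\ge5$ and $r\ge3$, measurable pieces were known, using choice on a null set (see [CGP]).

We give the first positive answers to both questions on $S^2$.

**Theorem A.** *Let $r\ge6$ be divisible by 2 or 3. Then $S^2$ is $r$-divisible with Borel pieces. The piece is an open spherical polygon together with half of each side, altered on a countable set.*

**Theorem B.** *For every $r\ge157$, the sphere $S^2$ can be partitioned into $r$ Borel sets that are congruent under $O(3)$.*

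**Corollary.** *If $r$ is as in Theorem A or B and $d\ge5$ is odd, then $S^{d-1}$ is $r$-divisible, by rotations, with Borel pieces.*

These three results do not use the axiom of choice. The next one uses it on a null set.

**Theorem C.** *The sphere $S^2$ is 4-divisible and 5-divisible with Lebesgue measurable pieces.*

Thus the measurable problem is settled for every even $r$. For rotations of $S^2$, it remains open for $r=3$, which is Wagon's original case, and for $r\ge7$ coprime to 6.

For Theorems A and B we start from a tiling by congruent polygons. The polygon has a half-turn symmetry, so each tile can be put in place in two ways. These choices do not change the picture, but they change the problem on the exceptional orbits. We choose them so that this problem can be solved by working outwards, as in Robinson's orbit-by-orbit method. The idea of a region that is a sector about two different points comes from the disc tilings of Haddley and Worsley [HW]. The amalgam computations are in the spirit of Radin and Sadun [RS].

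## 2. Conventions

Let $T$ be a finite subset of a group $\Gamma$ acting on a set $X$, and let $E\subseteq X$. The product $TE$ is *direct* if the map $T\times E\to X$ is injective. We call $E$ a *solution on $X$* if this map is bijective. Solutions pull back along equivariant maps, and solutions on disjoint invariant sets can be combined.

Solutions on $\Gamma/\Sigma$ correspond to solutions $E$ on $\Gamma$ with $E\Sigma=E$. We call these *$\Sigma$-invariant*. Their existence passes to conjugates and subgroups of $\Sigma$.

We use the ping-pong lemma in the following form. Let $K$ be a proper subgroup of both $G_1$ and $G_2$, of index at least 3 in one of them. Suppose $U,U'$ are disjoint non-empty $K$-invariant sets with $(G_1\setminus K)U\subseteq U'$ and $(G_2\setminus K)U'\subseteq U$. Then $\langle G_1,G_2\rangle=G_1*_KG_2$.

In a subgroup of $SO(3)$, the stabiliser of a point of $S^2$ is abelian. So in an action on a tree, it preserves the fixed subtree of each of its elements.

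In Sections 3–5 every choice is made from an explicitly enumerated set, and we always take the first option.

## 3. The tile

Fix integers $m,r$ with $r/4<m\le r/2$, and put $\theta=2\pi m/r$. Let $p$ be the north pole, let $a$ be the rotation about $p$ by $2\pi/r$, and let $\alpha=a^m$. Let $q$ be the point of longitude 0 with
$$p\cdot q=c:=\frac{-\cos\theta}{1-\cos\theta}\in(0,\tfrac12].$$
Then $q\cdot\alpha q=c^2+(1-c^2)\cos\theta=-c$.

Put $q'=-\alpha^{-1}q$, and let $C$ be the path of shortest arcs $p\to q\to q'\to-p$. Its three arcs have length $\arccos c<\pi/2$. The outer two lie on meridians, and the middle one has its midpoint on the equator. Hence height decreases strictly along $C$.

Let $A_0$ and $B$ be the open regions swept out by rotating $C\setminus\{\pm p\}$ about $p$ through the angles in $(0,2\pi/r)$ and $(0,\theta)$, respectively. Both are hexagons, where straight angles are allowed. The hexagons $a^iA_0$ tile the sphere side-to-side, and those with $0\le i<m$ tile $B$. The vertices of $B$, in order, are
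$$p,\ q,\ q',\ -p,\ -q,\ \alpha q.$$

Let $\zeta$ be the half-turn negating $p$ and $q$, and put $\sigma=a^{1-m}\zeta$. Let $\mu$ be the reflection exchanging $p$ and $q$. It commutes with $\zeta$.

**Lemma 1.** *We have $\sigma A_0=A_0$ and $\mu B=B$, and both maps permute the six sides.*

*Proof.* The half-turn $\zeta$ inverts rotations about $p$, and $\zeta C=\alpha C$. So $\sigma$ sends the rotation of $C$ by $\phi$ to its rotation by $2\pi/r-\phi$.

The inner products of $\alpha q$ with $(p,q)$ are $(c,-c)$, and those of $q'$ are $(-c,c)$. These two points have the same component normal to the plane of $p$ and $q$. So $\mu$ exchanges them, and hence permutes the sides of $B$. It preserves each side of the arc $[p,q]$, so $\mu B=B$. ∎

Put
$$D=\langle a,\zeta\rangle,\qquad Z=\langle\zeta\rangle,\qquad P=\{a^i,\ a^i\sigma:0\le i<m\}.$$
Since $\zeta a^i=a^{m-1-i}\sigma$, we have $\zeta P=P=P\sigma$. A *filling* is a subset of $P$ containing exactly one of $a^i,a^i\sigma$ for each $0\le i<m$. For any filling $T'$, the hexagons $tA_0$ with $t\in T'$ tile $B$.

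Suppose that fillings $T_j$, $j\in I$, are given. A *signal* is a pair of subsets of $I$. Complements of signals are taken in both coordinates. We call $(\emptyset,\emptyset)$ *empty* and $(I,I)$ *full*. For $E\subseteq O(3)$, $x\in O(3)$ and $g\in P$, define
$$\operatorname{sig}(x)=(\{j:x\in T_jE\},\{j:\zeta x\in T_jE\}),\qquad \operatorname{pat}(g)=(\{j:g\in T_j\},\{j:\zeta g\in T_j\}).$$
The signal at $x$ depends only on $E\cap Dx$. It equals the *pattern* $\operatorname{pat}(g)$ when $E\cap Dx=\{g^{-1}x\}$. Replacing $g$ by $\zeta g$ swaps the coordinates of its pattern, and replacing $g$ by $g\sigma$ complements it.

## 4. Proof of Theorem A

Write $r=km$, with $k=2$ if $r$ is even and $k=3$ otherwise. Then $m\ge3$ and $c=1/k$, and $m$ is odd if $k=3$. We use the following fillings, indexed by $\mathbb Z_k$, omitting $T_2$ if $k=2$:
$$\begin{aligned}T_0&=\{1,a,\dots,a^{m-2},a^{m-1}\},\\ T_1&=\{\sigma,a,\dots,a^{m-2},a^{m-1}\sigma\},\\ T_2&=\{\sigma,a,\dots,a^{m-2},a^{m-1}\}.\end{aligned}$$
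The patterns that occur are $(\{0\},\{1\})$, $(\{1\},\{0\})$, $(\mathbb Z_k,\emptyset)$ and their complements.

Let $\rho=-\zeta\mu$, the half-turn exchanging $p$ and $q$. Our $r$ rotations are
$$T=\bigcup_{j\in\mathbb Z_k}\alpha^j\rho\,T_j.$$

### 4.1. Reduction to two orbits

The points $\pm p,\pm\alpha^jq$ are the vertices of a regular hexagon if $k=2$, and of a cube if $k=3$. Let $F$ be the group of all rotations preserving this set. It contains $\rho$ and acts 2-transitively on the $k+1$ long diagonals. The stabiliser of the diagonal through $p$ is $K=\langle\alpha,\zeta\rangle$. The stabiliser of both diagonals through $p$ and $q$ is $Z$. Put $\Gamma=\langle D,F\rangle$.

By Lemma 1, $\alpha^j\rho B=(-\zeta)\alpha^{-j}B$. These $k$ hexagons tile the sphere side-to-side, and therefore so do the $r$ hexagons $tA_0$, $t\in T$.

Form $A_1$ by adding to $A_0$ each open half-side that has $A_0$ on its left when traversed towards the midpoint of the side. This rule is invariant under rotations. So the sets $tA_1$ cover every point exactly once, except for the vertices and the midpoints of sides.

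The arcs of $C$ are edges of the regular hexagon or cube. So all exceptional points lie in $\Gamma p\cup\Gamma x_0$, where $x_0$ is the midpoint of $[q,q']$. Outside these two countable orbits, $A_1$ is a solution. It remains to find a solution on each of them.

### 4.2. The tree

**Lemma 2.** $\Gamma=D*_KF$.

*Proof.* Use a stereographic coordinate $u$ in which $p=\infty$, $-p=0$ and $-q=1$. Then $q=1-N$, where $N=4$ if $k=2$ and $N=3$ if $k=3$. For a primitive $r$th root of unity $\omega$,
$$a(u)=\omega u,\qquad \zeta(u)=\frac{1-N}{u},\qquad \rho\zeta(u)=1+\frac N{u-1}.$$
Fix a $k$-adic absolute value on $\mathbb Q(\omega)$. Let $U=\{u:|u-1|^2\le|N|\}$, and let $U'$ be its complement in $\mathbb Q(\omega)\cup\{\infty\}$.

For a root of unity $\eta\ne1$, we have $|\eta-1|=|k|^{1/\varphi(k^s)}$ if $\eta$ has order $k^s$, and $|\eta-1|=1$ otherwise. Hence $|\eta-1|^2\le|N|$ exactly when $\eta^k=1$. Also $\zeta U=U$, because $\zeta(u)-1=(1-u-N)/u$. So $K$ preserves $U$, and $D\setminus K$ maps $U$ into $U'$.

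Finally, $\rho\zeta$ maps $U'$ into $U$, and hence so does $F\setminus K=K\rho\zeta K$. Ping-pong applies. ∎

Call the cosets $D\gamma$ *nodes*, the cosets $F\gamma$ *cells*, and the cosets $K\gamma$ *edges*. By Lemma 2 they form a tree, in which $K\gamma$ joins $D\gamma$ to $F\gamma$. The group $\Gamma$ acts on it on the right.

Regard the coset $Zx$ as an *arrow* from the edge $Kx$ to the edge $K\rho x$. A cell has $k+1$ edges, with exactly one arrow from each to each other. The arrows out of $Kx$ are $Z\alpha^jx$, and the arrows into $Ky$ are $Z\rho\alpha^iy$.

Let $E\subseteq\Gamma$, and suppose all products $T_jE$ are direct. Write $\operatorname{sig}(\rho\alpha^iy)=(J_i,J_i')$. Through this arrow, $TE$ covers $\alpha^{j+i}y$ for $j\in J_i$, and $\alpha^{j-i}\zeta y$ for $j\in J_i'$. So $TE$ covers $Ky$ exactly once if and only if

$$\text{the sets }J_i+i\text{ partition }\mathbb Z_k,\quad\text{and so do the sets }J_i'-i.\tag{1}$$

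We say that the node $Dx$ *sends* $\operatorname{sig}(x)$ to the edge $K\rho x$.

### 4.3. Local rules

The *configuration* at a node is its intersection with $E$. Call it *standard* if it lies in a single coset $\langle\alpha,\sigma\rangle z$.

**Lemma 3.** *The product of a filling with a standard configuration is direct. Given $x\in\Gamma$, a tuple $(\operatorname{sig}(\alpha^jx))_{j\in\mathbb Z_k}$ arises from a standard configuration at $Dx$ if and only if, for some $g\in P$, each entry is empty, full, $\operatorname{pat}(g)$, or the complement of $\operatorname{pat}(g)$.*

*Proof.* The products $T_l\{1,\sigma\}=P$ and $P\langle\alpha\rangle=D$ are direct, which gives the first claim. The second product also shows that every coset of $\langle\alpha,\sigma\rangle$ in $Dx$ contains $g^{-1}x$ for some $g\in P$.

This coset is the union of the $k$ pairs $\{z_j,\sigma z_j\}$, where $z_j=g^{-1}\alpha^jx$. The sets $Pz_j$ are disjoint, and $Z\alpha^jx\subseteq Pz_j$. So $\operatorname{sig}(\alpha^jx)$ depends only on $E\cap\{z_j,\sigma z_j\}$. The four subsets of this pair give the four stated signals. ∎

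Call a signal *constant* if each coordinate is $\emptyset$ or $\mathbb Z_k$. Let $\mathcal S_1$ consist of the constant signals, $(\{1\},\{0\})$, and its complement. Define $\mathcal S_{-1}$ likewise using $(\{0\},\{1\})$.

A configuration is *good* if its products with the $T_j$ are direct and, for each $x$ in the node, the signals $\operatorname{sig}(\alpha^jx)$ lie all in $\mathcal S_1$ or all in $\mathcal S_{-1}$. By Lemma 3, standard configurations are good.

**Lemma 4.** *Suppose one node adjacent to a cell has a good configuration. Then the other $k$ adjacent nodes can be given standard configurations so that the cell is covered exactly once.*

*Proof.* Let $Kx$ be the edge to the given node, and let its outgoing signals lie in $\mathcal S_i$, where $i=\pm1$. The other edges of the cell are $Ky_j$, where $y_j=\rho\alpha^jx$.

If $Ky_j$ receives $(J,J')$ from the given node, prescribe
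$$\operatorname{sig}(\rho\alpha^iy_j)=(J^c-i,\ J'^c+i).$$
This signal lies in $\mathcal S_{-i}$, so it is empty, full or a pattern. Prescribe the full signal on one arrow into $Kx$, and the empty signal on all remaining arrows. Then (1) holds on every edge of the cell.

Since $\rho\alpha^i\rho\notin K$, we can write $K\rho\alpha^i\rho=K\rho\alpha^{i'}$. The arrow $Z\rho\alpha^iy_j$ therefore starts at $Ky_{j+i'}$. So each new node must send at most one signal that is neither empty nor full, and Lemma 3 provides its configuration. ∎

Let $\Sigma\le\Gamma$. Suppose that a $\Sigma$-invariant set of cells, the *core*, forms a subtree together with its adjacent nodes, and that $\Sigma$ acts freely on all other cells. Suppose these nodes have good configurations, chosen $\Sigma$-invariantly, that cover the core exactly once.

Then there is a $\Sigma$-invariant solution. Indeed, treat the remaining cells in order of distance from the core, apply Lemma 4 to one cell in each $\Sigma$-orbit, and translate the result by $\Sigma$.

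### 4.4. The two exceptional orbits

**The orbit of $p$.** The element $a$ fixes only the node $D$ in the tree, so the stabiliser of $p$ is $\Sigma=\langle a\rangle$. Take the cells adjacent to $D$ as the core. The group $\Sigma$ permutes their other $r$ nodes $D\rho a^i$ freely and transitively.

Leave $D$ empty. Give $D\rho$ a standard configuration with $\operatorname{sig}(\rho)=(\{0\},\{1\})$ that sends the full signal to $K\rho\alpha$. If $k=3$, let it send the empty signal to the remaining edge of $F$. Translate by $\Sigma$.

On the edge $K$ we have $(J_i,J_i')=(\{0\},\{1\})$ for all $i$, so (1) holds. Every other edge of $F$ receives one full signal and nothing else. Hence the core is covered exactly once.

**The orbit of $x_0$.** The point $x_0$ is fixed by the half-turn $\xi=\alpha^{-1}\zeta$, which permutes the diagonals by a transposition. So $\xi$ exchanges two edges $e,e'$ of the cell $F$ and fixes the others.

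If $Ky$ is one of the fixed edges, then $y\xi=\kappa y$ with $\kappa\in K\setminus\langle\alpha\rangle$. (For $k=2$ we have $\kappa=\xi$; for $k=3$ use that $\kappa$ is an involution.) Thus $\xi$ exchanges the two $\langle\alpha\rangle$-cosets in $Ky$. It also sends the edge $Ka^iy$ at the node $Dy$ to $Ka^{-i}y$, where $i\in\mathbb Z_m$.

*Case 1: $m$ is odd.* Then $F$ is the only cell fixed by $\xi$. So the stabiliser of $x_0$ lies in $F$, and equals $\langle\xi\rangle$. Take $F$ as the core and leave the fixed nodes empty.

Let the node at $e$ send the full signal to $e'$, and $(\mathbb Z_k,\emptyset)$ to each fixed edge. Give the node at $e'$ the $\xi$-translate of this configuration. These two nodes cover opposite $\langle\alpha\rangle$-cosets in each fixed edge, so $F$ is covered exactly once.

*Case 2: $m$ is even.* Then $k=2$ and $m\ge4$. Since $\xi=a^{-m/2}\zeta a^{m/2}$, we may replace $x_0$ by a point on the axis of $\zeta$.

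The element $\zeta$ is central in $F$, so it fixes all three adjacent nodes. At each of them it fixes one further cell, on which it acts as $\xi$ acts on $F$. At the node $D$, this cell is $Fa^{m/2}$. These four cells form the core. The stabiliser $\Sigma$ preserves its centre $F$, so $\Sigma$ is the cyclic subgroup of order 6 in $F$.

Give $D$ the $\zeta$-invariant configuration $Z$, and translate by $\Sigma$. The products
$$T_0Z=\{1,a,\dots,a^{m-1}\}Z,\qquad T_1Z=\{a^{1-m},1,a,\dots,a^{m-2}\}Z$$
are direct. The signals $\operatorname{sig}(a^i)$ are constant, except that
$$\operatorname{sig}(a^{m-1})=(\{0\},\{1\}),\qquad\operatorname{sig}(a^{1-m})=(\{1\},\{0\}).$$
These two arrows leave the distinct edges $Ka^{-1}$ and $Ka$, so the configuration is good. Moreover $\operatorname{sig}(1)$ is full and $\operatorname{sig}(\alpha)$ is empty. Since $\Sigma$ permutes the edges of $F$ cyclically, $F$ is covered exactly once.

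In the cell $Fa^{m/2}$, the node $D$ sends constant signals to the other two edges $f$ and $f'$. Let the node at $f$ send to $f'$ the constant signal that completes (1), and send $(\mathbb Z_2,\emptyset)$ to $Ka^{m/2}$. Lemma 3 allows this. Translate by $\Sigma$. As in Case 1, this covers the other three core cells exactly once.

Both orbits therefore have solutions, and Theorem A follows. ∎

## 5. Proof of Theorem B

By Theorem A we may assume that $r\ge157$ is coprime to 6. Put $m=\lceil r/4\rceil\ge40$ and $\varepsilon=4m-r\in\{1,3\}$. Then $m$ is coprime to $r$. Define
$$b_0=1,\qquad b_1=\alpha^{13}=a^{m+3\varepsilon},\qquad b_2=\alpha^{50}=a^{2m+12\varepsilon}.$$
Since $3m+12\varepsilon\le r$, the three regions $b_jB$ are disjoint.

For $I=\{0,1,2\}$ there are 64 signals. They form 20 orbits under swapping and complementation. The patterns of $a^i$ for $0\le i<20$ can be prescribed freely, because the indices $i$ and $m-1-i$ are all distinct. So we may choose fillings $T_0,T_1,T_2$ for which *every signal is a pattern*. Put
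$$T_*=\langle a\rangle\setminus\bigcup_jb_jP,\qquad T=T_*\cup\bigcup_jb_j\mu T_j,\qquad\Gamma=\langle D,\mu,-1\rangle.$$
By Lemma 1, the $r$ hexagons $tA_0$, $t\in T$, tile the sphere.

Let $G$ be the great circle through $p$ and $q$. All sides of these hexagons lie in $\Gamma G$, since $[q,q']=\mu\alpha[p,q]$. Hence $A_0\setminus\Gamma G$ is a solution on $S^2\setminus\Gamma G$.

### 5.1. An action on the hyperbolic plane

Consider the reflections $s_0=\mu\zeta$, $s_1=-\alpha\zeta$ and $s_2=-\zeta$. The first two act as distinct transpositions on $\{p,-q,-\alpha q\}$. Also $s_0$ commutes with $s_2$, and $s_1s_2=\alpha$. Their unit normals form a basis of $\mathbb R^3$, with mutual inner products $0$, $\pm\frac12$ and $\pm\cos(\pi m/r)$. The two signs can be chosen freely.

Since $\gcd(m,r)=1$, a Galois automorphism sends $\cos(\pi m/r)$ to $\pm\cos(\pi/r)$. So $W=\langle s_0,s_1,s_2\rangle$, written in this basis, is Galois conjugate to the faithful geometric representation of the $(2,3,r)$ Coxeter group.

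Thus $W$ is isomorphic to the symmetry group of the tiling of $\mathbb H^2$ by equilateral triangles, $r$ at each vertex. Its centre is trivial, so $\Gamma=W\times\{\pm1\}$. Let $\Gamma$ act on $\mathbb H^2$ through $W$.

There are adjacent vertices $o,o'$ such that $\alpha$ rotates about $o$ by $\pm2\pi/r$, $\zeta$ reflects in the line $oo'$, and $\mu$ exchanges $o$ and $o'$. Say that $\gamma\in\Gamma$ *lies over* the directed edge $(\gamma^{-1}o,\gamma^{-1}o')$, and that the node $D\gamma$ lies over $\gamma^{-1}o$.

A node over $v$ contains exactly one coset $Zx$ over each directed edge leaving $v$. Left multiplication by $\mu$ reverses the edge. Left multiplication by $\alpha$ turns it one step about $v$.

Measure angles in units of $2\pi/r$. For adjacent vertices $v,w$ and any other point $y$, possibly ideal, we have
$$\angle_v(w,y)\cdot\angle_w(v,y)<1.1.\tag{2}$$
To see this, let $R$ be the edge length. Then $\cosh(R/2)=1/(2\sin(\pi/r))$, so $e^{R/2}\ge r/\pi-1$. In a triangle with a side of length $R$, the tangents of the two adjacent half-angles have product at most $e^{-R}$, with equality when the third vertex is ideal. So the product in (2) is at most $(1-\pi/r)^{-2}<1.1$. For collinear points it is zero.

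### 5.2. Invariant solutions

**Proposition 5.** *Let $\Sigma\le\Gamma$ either fix a point $Y$ of $\mathbb H^2$ or act cocompactly on a geodesic $Y$. Suppose that no vertex is fixed by two different conjugates of $\zeta$ lying in $\Sigma$. Then there is a $\Sigma$-invariant solution.*

*Proof.* Let $Y_0$ consist of the point $Y$, or of the two ideal endpoints of $Y$. The *height* of a vertex is its distance from $Y$. Only finitely many heights lie below any given bound.

Call an edge *symmetric* if it is fixed pointwise by a conjugate of $\zeta$ in $\Sigma$. Since $r$ is odd, each vertex lies on at most one symmetric edge.

Call a neighbour $w$ of $v$ a *child* of $v$ if $vw$ is not symmetric and $\angle_v(w,y)\ge5$ for all $y\in Y_0\setminus\{v\}$. Say that this child *touches* each of its neighbours $v'$ with $\angle_w(v,v')\ge2$. We need three facts.

**(a)** *A vertex has at most one parent, and the parent has smaller height.*

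If $w$ is a child of $v$, then (2) gives $\angle_w(v,y)<1/4$ for all $y\in Y_0$. This determines $v$. Comparing the two angles shows that $Y_0$ lies strictly on the side of $v$ of the perpendicular bisector of $vw$. By convexity, so does $Y$.

**(b)** *The vertices touching $v'$ have smaller height than $v'$. There are at most two, and if there are two they are consecutive neighbours of $v'$. If $v'$ has a parent, no other vertex touches it.*

If $w$ touches $v'$, then $\angle_w(v',y)>7/4$ for all $y\in Y_0$. So (2) gives $\angle_{v'}(w,y)<3/4$. The first assertion follows as in (a), and the second is immediate. For the third, the angle at $v'$ between $w$ and the parent is less than $3/4+1/4$.

**(c)** *If $z$ belongs to a node over $v$, then at least one of the three elements $b_j^{-1}z$ lies over an edge from $v$ to a child.*

The three edges are at relative positions $0,13,50$. So at most one is within angle 5 of the direction to any given $y\in Y_0\setminus\{v\}$. Suppose that none leads to a child. Then $Y_0=\{y_1,y_2\}$, two of the edges are within 5 of the directions to $y_1$ and $y_2$ respectively, and the third is symmetric.

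The reflection in this third edge preserves $Y_0$. The edge points to neither $y_1$ nor $y_2$, so the reflection exchanges them. Hence twice the position of the third edge, minus the other two positions, is within 10 of a multiple of $r$. But this number is $-63$, $-24$ or $87$, a contradiction.

**Construction.** Nodes over vertices without a parent stay empty. A node over a child $w$ of $v$ will contain exactly one point $z=g^{-1}x$ of $E$. Here $x$ is an element of the node lying over $(w,v)$, and $g\in P$ is to be chosen.

The set $Tz$ consists of $T_*z$, in the same node, and the elements $b_j\mu x'$ with $x'\in T_jz\subseteq Pz$. We have $x\in Pz$ and $P\cap\alpha^{\pm1}P=\emptyset$. So $Pz$ avoids the two edges at $w$ next to $(w,v)$. Therefore $Tz$ lies only over $w$, its parent, and vertices that $w$ touches.

Treat the vertices in order of height. When treating $v$, we choose the points in the nodes over its children. By (a) and (b), the points over $v$ and over the vertices touching $v$ have already been chosen. They cover no element of a node over $v$ twice, for the following reasons.

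- A touching vertex contributes a subset of $\bigcup_jb_jZy$, where $Zy$ lies over the edge from $v$ to that vertex. These sets are disjoint for consecutive neighbours, since $b_j\ne b_{j'}\alpha^{\pm1}$.
- Suppose $v$ has a parent and the node contains the point $z$ of $E$. Only the parent can touch $v$, and its contribution lies in $\bigcup_jb_jPz$. This set is disjoint from $T_*z$.

For each element $z'$ over $v$ that is not yet covered, take the least $j$ given by (c), and demand that $\mu b_j^{-1}z'\in T_jE$. In each node over a child, these demands specify one signal at the element $x$ pointing to $v$. Choose $g$ whose pattern is exactly this signal. Now every element over $v$ is covered exactly once, and no later choice affects it.

An element of $\Sigma$ that fixes a node over a child also fixes the edge to the parent. It is therefore trivial or a conjugate of $\zeta$, and the latter is excluded because the edge is not symmetric. So $\Sigma$ acts freely on these nodes. The demands are $\Sigma$-invariant, so we can choose in one node of each orbit and translate. ∎

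### 5.3. Conclusion

The setwise stabiliser $\Sigma_G$ of $G$ is the centraliser of $s_2$. Since $W$ is a cocompact discrete group, this centraliser acts cocompactly on the mirror of $s_2$ in $\mathbb H^2$. Two different conjugates of $\zeta$ fixing a vertex have as product a non-trivial rotation of odd order, which preserves no geodesic. So Proposition 5 gives a $\Sigma_G$-invariant solution $E$.

Let $Q$ be the countable invariant set of points lying on two distinct circles $\gamma G$. There is an equivariant map $\Gamma G\setminus Q\to\Gamma/\Sigma_G$. Pulling back, the Borel set $EG\setminus Q$ is a solution on $\Gamma G\setminus Q$.

The stabiliser of a point of $Q$ is virtually abelian. Since $W$ is discrete and cocompact, this stabiliser fixes a point of $\mathbb H^2$ or acts cocompactly on a geodesic. It contains at most one half-turn of $S^2$, and hence at most one conjugate of $\zeta$. So Proposition 5 gives a solution on each orbit in $Q$.

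The union of these solutions with $A_0\setminus\Gamma G$ proves Theorem B. ∎

*Proof of the Corollary.* We use the standard lift (see [CGP, Section 5]). Suppose that the sets $\gamma_iA$ partition $S^{d-1}$ and the sets $\beta_iJ$ partition $S^1$. Then the images under $\gamma_i\oplus\beta_i$ of
$$(A\times\{0\})\cup\{(x,y)\in S^{d+1}:y\ne0,\ y/|y|\in J\}$$
partition $S^{d+1}$. If the $\gamma_i$ are rotations, take $J$ to be a half-open arc.

Otherwise we may assume that $r$ is odd. Take $J=\{e^{it}:|t|<\pi/r\}\cup\{-1\}$. This is a fundamental domain for the rotation of order $r$, and it is invariant under complex conjugation. So we can arrange that $\det\beta_i=\det\gamma_i$. Iterating gives all odd $d\ge5$. ∎

## 6. Proof of Theorem C

### 6.1. Reduction to the axes of a finite group

Notation is now reset. Let $\Gamma=H*_KL\le SO(3)$ consist of matrices with algebraic entries. Assume that $H$ is finite, that $[H:K]=r\ge3$, and that $L=K\sqcup K\rho$ with $\rho^2=1$.

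The cosets $H\gamma$, $L\gamma$ and $K\gamma$ are the vertices, edges and half-edges of an $r$-regular tree. Let $T=\{h_1l_1,\dots,h_rl_r\}$, where $H=\bigsqcup h_iK$ and $l_i\in L$. Then the union of the edges of any perfect matching is a solution.

**Lemma 6.** *Suppose that there is a solution on $\Gamma x$ for every $x\in S^2$ on a rotation axis of $H$. Then there is a Lebesgue measurable solution on $S^2$.*

*Proof.* The free $\Gamma$-orbits form a conull set. On it, the $H$-orbits and $L$-orbits form a Borel $r$-regular forest. We find a perfect matching almost everywhere by the method of Lyons and Nazarov [LN]; compare [CL, GMP]. Let $\lambda$ be normalised Lebesgue measure, and identify sets of vertices with $H$-invariant sets.

We use the spectral gap theorem [BG, BdS]. If a finite set of rotations with algebraic entries generates a dense subgroup, there is $\kappa>0$ with the following property: whenever $\lambda(S)\le\frac12$, some generator $g$ satisfies $\lambda(gS\setminus S)\ge\kappa\lambda(S)$.

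The set $H\cup\rho H\rho$ generates a group that is not virtually abelian, and hence is dense. The neighbourhood of a vertex set $S$ is $N(S)=H\rho S$. It follows that
$$\lambda(N(S))\ge(1+\kappa)\lambda(S)\qquad\text{whenever }\lambda(S)\le\tfrac12.$$

Take a Borel matching with no augmenting path of length at most $4n+1$. Let $S_j$ be the set of ends of alternating paths of even length at most $2j$ that start at an unmatched vertex.

In a forest, alternating walks are paths. So for $j\le n$, two adjacent vertices of $S_j$ would give a forbidden augmenting path. Thus $S_j$ is independent, and $\lambda(S_j)\le\frac12$. Every vertex of $N(S_j)$ is then matched to a vertex of $S_{j+1}$. Hence $\lambda(S_{j+1})\ge(1+\kappa)\lambda(S_j)$, and the unmatched set $S_0$ has measure at most $(1+\kappa)^{-n}$.

By Elek and Lippner [EL], any Borel matching can be turned into one with no augmenting path of length at most $4n+1$ by flipping Borel families of such paths. Do this successively for $n=1,2,\dots$. Each flip uses up two unmatched vertices, so stage $n$ changes a set of measure at most $(4n+2)(1+\kappa)^{1-n}$. By the Borel–Cantelli lemma, the matchings converge to a perfect matching on an invariant conull Borel set.

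By the axiom of choice, it now suffices to find a solution on each remaining orbit. Let $\Sigma$ be the stabiliser of one of its points. If a non-trivial element of $\Sigma$ fixes a vertex of the tree, the hypothesis applies.

Otherwise the abelian group $\Sigma$ acts freely on vertices. It is then trivial, of order 2 inverting an edge, or infinite cyclic translating an axis. Match the inverted edge, or match the axis vertices invariantly to neighbours off the axis, and continue outwards. This gives a $\Sigma$-invariant perfect matching. ∎

### 6.2. Four pieces

Take $p,q,\zeta,\rho$ as in Section 4 with $k=3$, and let $a$ be the quarter-turn about $p$. Put
$$H=\langle a,\zeta\rangle,\quad K=\langle\zeta\rangle,\quad L=\langle\zeta,\rho\rangle,\quad T=\{1,\ a,\ a^2\rho,\ a^3\zeta\rho\}.$$
The 3-adic argument of Lemma 2, over $\mathbb Q(i)$, shows that $\Gamma=H*_KL$. Up to conjugacy, the axes of $H$ are those of $a$, $a\zeta$ and $\zeta$.

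**The axes of $a$ and $a\zeta$.** Each of these elements fixes only the vertex $H$. So the point stabilisers are $\langle a\rangle$ and $\langle a\zeta\rangle$. Define a transitive action of $\Gamma$ on $\{1,2,3,4\}$ by
$$a\mapsto(12),\qquad\zeta\mapsto(12)(34),\qquad\rho\mapsto(13)(24).$$
The elements of $T$ send 1 to $1,2,3,4$ respectively. So the stabiliser $\Lambda$ of 1 is itself a $\Lambda$-invariant solution. Both $a$ and $a\zeta$ have a fixed point in this action, so both are conjugate into $\Lambda$.

**The axis of $\zeta$.** Call the half-edges $K\gamma$ and $Ka^2\gamma$ *opposite*. Call a line in the tree *straight* if it uses opposite half-edges at every vertex.

The fixed subtree of $\zeta$ is a straight line $\ell$, which the point stabiliser $\Sigma$ preserves. The group $\Sigma$ acts freely on the vertices off $\ell$. Indeed, a non-trivial element fixing such a vertex fixes a half-edge off $\ell$, so it is an involution other than $\zeta$. But $\Sigma$ has only one involution.

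Each vertex of $\ell$ lies on a second straight line. Colour that line alternately black and white, with the vertex on $\ell$ black. Put into $E$ its two half-edges at each black vertex.

Two opposite half-edges form a coset of $V=\langle a^2,\zeta\rangle$. Both products in
$$\{1,a\}V=H=\{a^2,a^3\zeta\}V$$
are direct. So every coloured vertex is covered exactly once. Complete $E$ by matching the uncoloured vertices outwards, $\Sigma$-invariantly.

Lemma 6 now gives the case $r=4$.

### 6.3. Five pieces

Let $\phi$ be the golden ratio. Let $H\cong A_5$ be the rotation group of the icosahedron whose vertices are the cyclic permutations of $(\pm1,0,\pm\phi)$. Let $L\cong S_4$ be the rotation group of the standard cube, and let $K=H\cap L\cong A_4$. Then $H\setminus K=KgK$, where
$$g=\frac12\begin{pmatrix}1&-\phi&\phi^{-1}\\ \phi&\phi^{-1}&-1\\ \phi^{-1}&1&\phi\end{pmatrix}.$$

Work in $\mathbb Z[\phi]/(2)=\mathbb F_4$, and put $v=(1,\phi,\phi^2)^{\mathsf T}$. Then $2g\equiv vv^{\mathsf T}$. Elements of $K$ reduce to cyclic permutation matrices, which have $v$ as an eigenvector. So for every $h\in H\setminus K$, the matrix $2h$ reduces to a non-zero multiple of $vv^{\mathsf T}$.

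Elements $l\in L\setminus K$ reduce to transposition matrices, so $v^{\mathsf T}lv\ne0$. If a reduced word has $n\ge1$ letters from $H\setminus K$, then $2^n$ times its value is therefore non-zero modulo 2. Hence the word is not the identity, and $\Gamma=H*_KL$.

Identify $H$ with $A_5$ so that $K$ is the stabiliser of 1. Let $c=(123)$ and $\tau=(12)(45)$. Choose $t\in H$ with $t(1)=4$, and an involution $\rho\in L\setminus K$. Put
$$T=\{1,\ c,\ c^2,\ t\rho,\ \tau t\rho\}.$$

Call the cosets $\langle c\rangle\gamma$ *triples*, the cosets $\langle\tau\rangle\gamma$ *pairs*, and the cosets $\langle c,\tau\rangle\gamma$ *clusters*. A cluster is a union of two triples, and also of three pairs. For $x$ on an edge, $Tx$ consists of a triple at one end and a pair at the other.

Write $e_i(\gamma)=Lh^{-1}\gamma$, where $h\in H$ and $h(1)=i$. These are the five edges at $H\gamma$. The *type* of the cluster of $\gamma$ is $\{e_4(\gamma),e_5(\gamma)\}$. The ten clusters at a vertex have the ten possible types.

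- The triple of $\gamma$ can be covered by any of three elements, one on each edge outside the type.
- The pair of $\gamma$ can be covered by either of two elements, one on each edge of the type.

Consequently, *any* choice of $E$ on one edge $e$ at a vertex can be extended over the other four edges so that the vertex is covered exactly once. Complete a cluster by pairs if its type contains $e$, and by triples otherwise.

So, for each point stabiliser $\Sigma$, it suffices to cover invariantly a subtree outside which $\Sigma$ acts freely. There are three kinds of axis.

**Order 5.** The fixed subtree is one vertex. The group $\Sigma$ has order 5 and permutes its clusters freely. Cover them invariantly by triples.

**Order 2.** The fixed subtree is one edge. The group $\Sigma$ is cyclic of order 4 and preserves it. Put the whole edge into $E$.

**Order 3.** The fixed subtree is a line $\ell$. Subgroups of order 3 are their own centralisers in $A_5$ and $S_4$. So $\Sigma$ preserves an orientation of $\ell$, its vertex stabilisers on $\ell$ have order 3, and it acts freely off $\ell$.

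At each vertex of $\ell$, consider the cluster whose type consists of the two edges of $\ell$. Cover it by pairs, using the incoming edge. The three elements used also cover three distinct triples at the preceding vertex, in clusters of other types. The group $\Sigma$ permutes all these other clusters freely. Cover their remaining triples invariantly, using edges off $\ell$.

Lemma 6 gives the case $r=5$, and Theorem C follows. ∎
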